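\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\VF}{\mathrm{VF}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\RES}{\mathrm{RES}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sy}{\mathcal S}
\newcommand{\Po}{\mathcal P}
\newcommand{\Se}{\mathbf S}
\newcommand{\Kb}{\overline{\mathbf K}}
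\newcommand{\e}{\varepsilon}
\newcommand{\tube}[1]{\left]#1\right[}
\DeclareMathOperator{\K}{\mathbf K}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\vrv}{vrv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Higher Serre invariants and motivic Milnor fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an Euler characteristic with values in modular symbols for sets definable over $\C((t))$ in an algebraically closed valued field, and we determine its kernel. Its term of degree zero is the motivic Serre invariant. As the main application, we find all the formulas of A'Campo type: the expressions in the multiplicities and the Euler characteristics of the strata of a resolution, linear in the latter, that do not depend on the resolution. They are classified by modular symbols. We also obtain birational invariants of varieties over $\C((t))$, and we show that the motivic zeta function does not determine the bounded integral.
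\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hrushovski-Kazhdan integral \cite{HK} expresses a definable set in a valued field in terms of varieties over the residue field and polyhedra over the value group. In its applications to singularities, by Hrushovski and Loeser \cite{HL} and by Forey and Yin \cite{FY}, each polyhedron is then replaced by its Euler characteristic or by a sum over its lattice points. This is how the A'Campo-Denef-Loeser formula, the motivic Milnor fiber, and the motivic zeta function come out. The goal of this paper is to recover information that is lost in this last step. It turns out to be of automorphic nature, and it accounts for every possible generalization of A'Campo's formula, in a sense made precise below.

Let us describe the construction. The ground field is $K=\C((t))$, and $\K\VF_*$ is the Grothendieck ring of $K$-definable sets in the field of Puiseux series. Put $\Kb=\K\Var_\C/([\A]-1)$. The ring of \emph{modular symbols} is the commutative graded ring $\Sy=\bigoplus_n\Sy_n$ with generators $\e_a$ of degree one, for $a\in\Q/\Z$, and relations
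\begin{equation}\label{rel}
\e_0=0,\qquad \e_{-a}=-\e_a,\qquad \e_a\e_b=\e_{a-b}\e_b+\e_a\e_{b-a}.
\end{equation}
Up to $2$-torsion, $\Sy_n$ is the sum over all levels of the antisymmetric symbol groups of Kontsevich, Pestun, and Tschinkel \cite{KPT}. In degree two these are Manin's symbols \cite{Man}. For a prime $p\geq5$, the part of level $p$ has rank $(p-5)(p-7)/24$, the dimension of the space of cusp forms of weight two on $\Gamma_1(p)$; see \cite{KPT}.

Our first result (Theorem~\ref{main}) is a surjective ring homomorphism
\[
\Se=\sum_n\Se_n:\K\VF_*\longrightarrow\Kb\otimes\Sy
\]
with an explicit kernel. It sends the open disc $\{\val x>a\}$ to $1+\e_a$. On smooth proper varieties, $\Se_0$ is the motivic Serre invariant of Loeser and Sebag \cite{LS}, so we call the $\Se_n$ the \emph{higher Serre invariants}. Unlike $\Se_0$, they need not vanish on sets without $K$-rational points.

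We next consider a nonconstant polynomial $f:(\C^d,0)\to(\C,0)$ and an embedded resolution $h$ of it. Write the divisor of $f\circ h$ as $\sum_iN_iE_i$. Let $E_I^\circ$ be the set of points that lie on $E_i$ exactly for $i\in I$, and let $N_I=(N_i)_{i\in I}$. Given a function $c$ from finite nonempty multisets of positive integers to an abelian group $G$, form the sum
\begin{equation}\label{acampo}
\sum_{I\neq\emptyset}\chi\bigl(E_I^\circ\cap h^{-1}(0)\bigr)\,c(N_I).
\end{equation}
We call $c$ an \emph{A'Campo formula} if, for all $d$ and $f$, this sum is independent of $h$. By A'Campo's theorem \cite{AC}, any $c$ supported on singletons is one; these compute the Lefschetz numbers of the iterates of the monodromy (see also \cite{DL}). To each tuple $N$ of $n+1$ positive integers with $\gcd N=1$ we attach a symbol $\langle N\rangle\in\Sy_n$, read off from the vertices of the simplex $\sum_iN_i\gamma_i=1$, $\gamma_i>0$. The following is Theorem~\ref{class}.

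\begin{thm*}
The A'Campo formulas with values in $G$ are exactly the functions
\[
c(N)=\varphi_m\bigl(\langle N/m\rangle\bigr),\qquad m=\gcd N,
\]
where $\varphi_1,\varphi_2,\ldots:\Sy\to G$ are group homomorphisms. The $\varphi_m$ are determined by $c$.
\end{thm*}

Thus the monodromy zeta function is the part of degree zero of a larger invariant. In degree two, each cusp form of weight two gives a formula in terms of the triple intersections. The part $m=1$ of the universal formula is the Euler characteristic of the higher Serre invariant of the nonarchimedean Milnor fiber. It is not determined by the motivic Milnor fiber (Example~\ref{mono}).

There are two further applications. The first is to birational geometry. The top part of $\Se$ is a birational invariant of $K$-varieties that vanishes on ruled ones (Theorem~\ref{bir}). Its numerical part is a scissors congruence class of the Berkovich skeleton, so we call it the \emph{Dehn invariant}. For the twist of a complex variety by a cyclic group, it recovers the antisymmetric form of the equivariant invariant of \cite{KPT}. That invariant is therefore the top term of a motivic measure on the ring $\K^{\hat\mu}\Var_\C[[\A]^{-1}]$ in which motivic Milnor fibers live (Proposition~\ref{fix}).

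The second application is a nonarchimedean form of Hilbert's third problem. The motivic zeta function of a bounded set records its motivic volume over every finite extension of $K$, and it is shown in \cite{FY} to factor through the bounded integral. We exhibit two bounded sets in the plane that have the same motivic zeta function but are not definably isomorphic, even stably and up to curves (Theorem~\ref{hilbert}). The symbol that separates them corresponds to the cusp form of level $11$.

The closest earlier work is the following. The groups $\Sy_n$ and the additivity of symbols on lattice cones are from \cite{KPT}, where they are applied to varieties with a finite group action by means of weak factorization. Kresch and Tschinkel \cite{KT} specialize such equivariant invariants in families. Here no group action is given, and the symbols come from the valuation. Yasuda \cite{Yas} lifts the Serre invariant modulo $([\A]-1)^2$ using the lengths of the edges of the skeleton, whereas $\Se_1$ records their endpoints. Turner and Wu \cite{TW} give rational polygons with the same Ehrhart function that are not equidecomposable under integral affine maps. Theorem~\ref{hilbert} is of the same nature, but it allows all definable bijections in the valued field. We do not settle whether the zeta function and symbols of this kind together form a complete set of invariants.

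In \S~\ref{sec:tech} we identify $\Sy$ with a scissors congruence ring. In \S~\ref{sec:HK} we collect what is needed from the Hrushovski-Kazhdan theory, and in \S~\ref{sec:retr} we construct $\Se$. The three applications occupy \S\S~\ref{sec:milnor}--\ref{sec:bounded}. Apart from the combinatorics of fans, neither resolution of singularities nor weak factorization is used outside \S~\ref{sec:milnor}.

\section{Technicalities}\label{sec:tech}

\subsection{Setting and notation}

We work in the algebraic closure $\tilde\C=\bigcup_m\C((t^{1/m}))$ of $K$, with valuation ring $\OO$, maximal ideal $\MM$, and value group $\Q$. As in \cite{FY}, we write $\VF=\tilde\C$ and $\RV=\tilde\C^\times/(1+\MM)$, with the natural maps $\rv:\VF^\times\to\RV$ and $\vrv:\RV\to\Q$. Definable means definable over $K$. For $I\subseteq\Q^n$, set $I^\sharp=\vrv^{-1}(I)$.

The definable subsets of $\Q^n$ are the boolean combinations of rational polyhedra. Those of $(\C^\times)^n=0^\sharp$ are the constructible sets. The Galois group $\hat\mu$ of $\tilde\C/K$ preserves every definable set, and it fixes $u\in\RV^n$ if and only if $\vrv(u)\in\Z^n$. Such a point $u$ is called $K$-rational.

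\subsection{Symbols and cones}

\begin{lem}\label{star}
For $a_1,\ldots,a_r\in\Q/\Z$, with $r\geq1$, we have
$\prod_i\e_{a_i}=\sum_i\e_{a_i}\prod_{j\neq i}\e_{a_j-a_i}$.
\end{lem}
\begin{proof}
We induct on $r$, the case $r=1$ being trivial. Multiply the identity by $\e_b$ and substitute $\e_{a_i}\e_b=\e_{a_i}\e_{b-a_i}+\e_b\e_{a_i-b}$. The first summands give the terms $i\leq r$ of the identity for $(a_1,\ldots,a_r,b)$. The second ones add up to $\e_b\prod_i\e_{a_i-b}$, by the inductive hypothesis for the elements $a_i-b$.
\end{proof}

A cone in $\Q^d$ is \emph{unimodular} if it is spanned by part of a basis of $\Z^d$. A \emph{star subdivision} of a unimodular fan is the subdivision at the sum of the generators of one of its cones. Every rational fan has a unimodular refinement. By the theorem of Morelli \cite{Mor} and W\l odarczyk \cite{Wl}, two unimodular fans with the same support are connected by star subdivisions and their inverses.

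\begin{lem}\label{extend}
Let $H$ be $\Q^d$ or a closed half-space bounded by a rational linear hyperplane. Let $\nu$ be a function from the $d$-dimensional unimodular cones in $H$ to an abelian group, additive under star subdivisions. Then $\nu$ extends uniquely to a finitely additive function on the boolean combinations of rational cones in $H$ that vanishes on sets with empty interior.
\end{lem}
\begin{proof}
Given such a set $C$, take a unimodular fan with support $H$ such that $C$ is a union of relative interiors of its cones. Sum $\nu$ over the maximal cones whose interiors lie in $C$. Two such fans have a common unimodular refinement. Passing to it does not change the sum, by the theorem just quoted, applied to each maximal cone.
\end{proof}

\begin{nota}
Let $x\in\Q^d$. For a basis $\ell_1,\ldots,\ell_d$ of the integral linear forms, put
\[
\beta_x\bigl(\{\ell_1\geq0,\ldots,\ell_d\geq0\}\bigr)=\e_{\ell_1(x)}\cdots\e_{\ell_d(x)}\in\Sy_d .
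\]
The star subdivision at the sum of the first $r$ generators has $r$ maximal cones. The $i$th one is obtained by replacing $\ell_j$ with $\ell_j-\ell_i$ for $j\leq r$, $j\neq i$. So Lemmas~\ref{star} and \ref{extend} apply to $\beta_x$.

For a definable $I\subseteq\Q^d$, let $T_xI$ be the conical set that agrees with $I-x$ near $0$. Define
\[
\beta(I)=\sum_{x\in\Q^d}\beta_x(T_xI).
\]
This sum is finite. Indeed, $I$ is a union of faces of a finite hyperplane arrangement. If $x$ is not a vertex of the arrangement, then $T_xI$ is invariant under translation along a rational line. We may then compute $\beta_x(T_xI)$ with a product fan, and the terms cancel in pairs because $\e_a+\e_{-a}=0$. For $d=0$, we set $\beta(\mathrm{point})=1$.
\end{nota}

\subsection{Symbols and polyhedra}

Let $\Po_d$ be the group generated by the definable subsets of $\Q^d$, subject to additivity, invariance under $\GL_d(\Z)\ltimes\Z^d$, and the vanishing of sets with empty interior. Cartesian product makes $\Po=\bigoplus_d\Po_d$ a graded ring. Let $\rho=[(0,\infty)]\in\Po_1$.

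\begin{prop}\label{poly}
The map $\beta$ induces an isomorphism of graded rings $\Po/(\rho)\to\Sy$ that sends $[(a,\infty)]$ to $\e_a$.
\end{prop}
\begin{proof}
By construction, $\beta$ respects the relations of $\Po_d$ and sends $(a,\infty)$ to $\e_a$. Product fans show that it is multiplicative. So it induces a ring homomorphism $\Po/(\rho)\to\Sy$.

The classes $[(a,\infty)]$ satisfy \eqref{rel} in $\Po/(\rho)$. The second relation holds because $[(a,\infty)]+[(-a,\infty)]=[\Q]=2\rho$. For the third, cut the quadrant $\{x>a,\ y>b\}$ along the line $x-y=a-b$. We obtain a homomorphism $\alpha:\Sy\to\Po/(\rho)$ with $\beta\circ\alpha=\mathrm{id}$.

It remains to show that $\alpha$ is onto. The indicator function of a rational polyhedron is the sum of those of its tangent cones at the vertices, modulo those of rational polyhedra that contain a line \cite[Chapter~6]{Bar}. A polyhedron that contains a line has class divisible by $[\Q]=2\rho$. A vertex cone can be cut into translates of unimodular cones, and each of these is equivalent to some $\prod_i(a_i,\infty)$.
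\end{proof}

\begin{exam}\label{eleven}
Let $\eta:\Z/11\to\Z$ be $1$ on $\{3,4\}$, be $-1$ on $\{-3,-4\}$, and be $0$ elsewhere. It is odd, and $\eta(x^{-1})=\eta(x)$. Checking the nine values $x\neq0,1$ gives $\eta(x)=\eta(x-1)+\eta(x^{-1}-1)$. Set
\[
\varphi(\e_{a/11}\e_{b/11})=\eta(b/a)\qquad(a,b\not\equiv0\bmod 11),
\]
and set $\varphi=0$ on all other products of two generators. The three properties of $\eta$, together with $\eta(\pm1)=0$, say that $\varphi$ respects \eqref{rel}. So it defines a homomorphism $\varphi:\Sy_2\to\Z$.
\end{exam}

\begin{exam}\label{two}
There is a graded ring homomorphism
\[
\theta:\Sy\longrightarrow(\Z/2)[e_1,e_2,\ldots]/(e_1^2,e_2^2,\ldots)
\]
with $\theta(\e_a)=e_j$, where $2^j$ is the $2$-part of the order of $a$ and $e_0=0$. Only the third relation needs comment. If $a$ and $b$ have the same $j$, both sides map to $0$. If $a$ has the larger $j$, then $a-b$ has the same $j$ as $a$, and we use $e_j^2=0$.
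\end{exam}

\section{Hrushovski-Kazhdan style integral}\label{sec:HK}

We use the categories of \cite[\S~3]{FY}. The objects of $\VF[n]$ are the definable sets of $\VF$-dimension at most $n$ with finite $\RV$-fibers, and $\VF_*=\bigcup_n\VF[n]$. An object of $\RV[n]$ is a definable set $U$ in $\RV\cup\{\infty\}$ with a definable finite-to-one map $g:U\to\RV^n$. In both categories the morphisms are all the definable bijections. The subcategory $\RES[n]$ of $\RV[n]$ consists of the objects with $\vrv(U)$ finite. The \emph{lift} of $(U,g)$ is
\[
\LL U=\{(x,u)\in\VF^n\times U:\rv(x)=g(u)\}.
\]
Let $[1]\in\K\RV[1]$ be the class of the point $1$, and let $\mathbf P=[1]-[(0,\infty)^\sharp]\in\K\RV[1]$.

\begin{thm}[{\cite[Theorem~8.8]{HK}}]\label{HKthm}
Every object of $\VF[n]$ is isomorphic to a disjoint union of lifts of objects of $\RV[i]$, $i\leq n$. The map $\LL$ induces a ring isomorphism, whose inverse is denoted by
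\[
\textstyle\int:\K\VF_*\longrightarrow\K\RV[*]/(\mathbf P-1).
\]
\end{thm}

\begin{lem}[{\cite[Theorem~5.5]{Yin}; see \cite[\S~6]{FY}}]\label{contract}
Let $A\subseteq\VF^n$ and $r:A\to\RV$ be definable. Then the isomorphism $A\cong\LL U$ of Theorem~\ref{HKthm} can be chosen so that $r$ factors through a definable map $U\to\RV$.
\end{lem}

\begin{defn}\label{cell}
Let $\Delta\subseteq\Q^n$ be a nonempty relatively open convex polyhedron, with affine hull $H$ of dimension $d$. The integral linear forms that are constant on $H$ form a saturated lattice. A basis of this lattice gives a monomial map $q_H:\RV^n\to\RV^{n-d}$, which sends $H^\sharp$ to $\alpha^\sharp$ for a single $\alpha\in\Q^{n-d}$. A \emph{cell over} $\Delta$ is a set
\[
C=\Delta^\sharp\cap q_H^{-1}(V),\qquad V\subseteq\alpha^\sharp\ \text{definable}.
\]
Completing the basis gives monomial coordinates in which $C=V\times\Delta'^\sharp$, with $\Delta'$ open in $\Q^d$. We call $H$ and $C$ \emph{integral} if $H$ meets $\Z^n$, or equivalently if $\alpha\in\Z^{n-d}$.
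\end{defn}

\begin{lem}\label{decomp}
For every definable $U\subseteq\RV^n$, there is a finite partition of $\Q^n$ into relatively open convex polyhedra $\Delta$ such that each $U\cap\Delta^\sharp$ is a cell over $\Delta$, possibly empty. Every finer partition has the same property.
\end{lem}
\begin{proof}
By \cite[Lemma~3.21]{HK} and its proof (see \cite[\S~5]{FY}), there is a finite definable partition of $\vrv(U)$ into sets $D$ such that $U\cap D^\sharp=D^\sharp\cap q^{-1}(W)$. Here $q$ is a monomial map and $W$ is a definable set with $\vrv(W)$ a single point. For any polyhedron $\Delta\subseteq D$ with hull $H$, the linear forms that define $q$ are constant on $H$. So $q$ factors through $q_H$.
\end{proof}

\section{Retraction to modular symbols}\label{sec:retr}

Let $C=V\times\Delta'^\sharp$ be a cell. If $C$ is integral, division by $\rv(t)^\alpha$ identifies $V$ with a constructible set $\bar V\subseteq(\C^\times)^{n-d}$, and we put
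\[
s(C)=[\bar V]\otimes\beta(\Delta')\in\Kb\otimes\Sy_d .
\]
Other choices of coordinates change $\bar V$ by an isomorphism and $\Delta'$ by an element of $\GL_d(\Z)\ltimes\Z^d$, so they give the same value. If $C$ is not integral, we put $s(C)=0$. For a definable $U\subseteq\RV^n$, let $s(U)=\sum_\Delta s(U\cap\Delta^\sharp)$, for a partition as in Lemma~\ref{decomp}.

\begin{lem}
The element $s(U)$ does not depend on the partition. It is additive and multiplicative in $U$.
\end{lem}
\begin{proof}
For the first claim it suffices to subdivide the polyhedron $\Delta$ under a cell $C$. If $C$ is not integral, none of the new cells is. Suppose that $C$ is integral. The pieces of $\Delta$ of full dimension carry the same set $V$, and by Proposition~\ref{poly} their contributions add up to $s(C)$. Over a piece of codimension $e>0$, the new cell is either not integral or has constructible part $\bar V\times\Gm^e$. In both cases it contributes $0$, since $[\Gm]=0$ in $\Kb$.

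Additivity follows by using a common partition. A product of two cells is a cell, which is integral exactly when both factors are. This gives multiplicativity.
\end{proof}

\begin{lem}\label{inv}
If there is a definable bijection $U\to U'$, then $s(U)=s(U')$.
\end{lem}
\begin{proof}
By passing to the graph, it suffices to show $s(C)=s(\pr C)$ whenever a coordinate projection $\pr:\RV^{n'}\to\RV^n$ is injective on a definable set $C$. By additivity, we may assume that $C$ is a nonempty cell. Let $H$ and $V$ be as in Definition~\ref{cell}.

Let $\Lambda\subseteq\Z^{n'}$ be the lattice of integral vectors parallel to $H$. The subtorus $\Lambda\otimes\C^\times$ of $(\C^\times)^{n'}$ acts freely on $C$, so $\pr$ is injective on it. Hence $\pr$ maps $\Lambda$ isomorphically onto a saturated sublattice of $\Z^n$. Put $H_1=\pr H$. Choose $d$ monomials that complete $q_{H_1}$ to a coordinate system on $\RV^n$. Their pullbacks restrict to a basis of the dual of $\Lambda$, so they complete $q_H$ to a coordinate system on $\RV^{n'}$. In these coordinates $\pr=p\times\mathrm{id}$ for a monomial map $p$, and
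\[
C=V\times\Delta'^\sharp,\qquad \pr C=p(V)\times\Delta'^\sharp .
\]
The bijection $p:V\to p(V)$ commutes with $\hat\mu$, and a nonempty cell is integral exactly when $\hat\mu$ acts trivially on its first factor. So $C$ is integral if and only if $\pr C$ is. In that case $p$ induces a bijective morphism of complex constructible sets, which therefore have the same class.
\end{proof}

We extend $s$ to sets in $\RV\cup\{\infty\}$ by partitioning them according to which coordinates are infinite and deleting those coordinates. This gives a ring homomorphism $s:\K\RV[*]\to\Kb\otimes\Sy$. We have $s([1])=1$, and $s(I^\sharp)=1\otimes\beta(I)$ for definable $I\subseteq\Q^n$. In particular, $s(\mathbf P-1)=-\e_0=0$.

\begin{defn}
The \emph{higher Serre invariant} is $\Se=s\circ\int$. Its component in $\Kb\otimes\Sy_n$ is $\Se_n$.
\end{defn}

Let $\mathcal F_n\subseteq\Kb\otimes\Sy$ be the subgroup generated by the elements $[V]\otimes\sigma$ with $\sigma\in\Sy_d$ and $\dim V+d\leq n$.

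\begin{thm}\label{main}
The map $\Se:\K\VF_*\to\Kb\otimes\Sy$ is a surjective ring homomorphism. Its kernel is the ideal generated by $[\MM\smallsetminus0]$, by $[\OO^\times]$, and by the lifts of the objects of $\RES[*]$ without $K$-rational points. If $A\in\VF[n]$, then $\Se(A)\in\mathcal F_n$.
\end{thm}
\begin{proof}
Let $Q$ be the quotient of $\K\RV[*]$ by $\mathbf P-1$, by $[(0,\infty)^\sharp]$, by $[\Gm]$, and by the objects of $\RES[*]$ without $K$-rational points. All of these are killed by $s$. By Theorem~\ref{HKthm}, we must show that $s:Q\to\Kb\otimes\Sy$ is an isomorphism.

In $Q$ we have $[1]=1$, so the class of an object $(U,g)$ depends only on $U$. Regarding constructible subsets of tori as sets in $\RV$ gives a ring homomorphism $\Kb\to Q$. For $\gamma\in\Q$, the set $\gamma^\sharp$ is either isomorphic to $\Gm$ or has no $K$-rational point, so its class in $Q$ is zero. Hence $[I^\sharp]=0$ whenever $I$ has empty interior, and $I\mapsto I^\sharp$ gives a ring homomorphism $\Po/(\rho)\to Q$. By Proposition~\ref{poly}, we obtain $j:\Kb\otimes\Sy\to Q$ with $s\circ j=\mathrm{id}$. Integral cells lie in the image of $j$, and the other cells vanish in $Q$. So $j$ is onto by Lemma~\ref{decomp}.

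The last claim follows from Theorem~\ref{HKthm}, since a nonempty cell $V\times\Delta'^\sharp$ has $\RV$-dimension $\dim V+d$.
\end{proof}

\begin{rem}
It would be shorter to define $s$ through the map
\[
\Psi:\K\RES[*]\otimes_{\K\Gamma^{\mathrm{fin}}[*]}\K\Gamma[*]\longrightarrow\K\RV[*],
\]
which is recalled as an isomorphism in \cite[\S~3]{FY}. However, with the definitions given there, $\Psi$ is not injective over $\C((t))$. Take $W=\{u\in\RV:u^3=\rv(t)\}\in\RES[0]$. The bijection $(u,v)\mapsto(u,uv)$ shows that $[W]\otimes[(0,\infty)]$ and $[W]\otimes[(1/3,\infty)]$ have the same image. On the other hand, the Euler characteristic on $\RES[*]$ and the map $\beta$ on $\Gamma[*]$ agree on $\Gamma^{\mathrm{fin}}[*]$. Their product sends the two tensors to $0$ and to $3\e_{1/3}\neq0$. The o-minimal Euler characteristics used in \cite{FY} are invariant under all translations, so they respect this extra relation.
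\end{rem}

Two rules suffice for the computations below.

\begin{lem}\label{vanish}
Let $A\subseteq\VF^n$ be definable. If there is a definable function $A\to\VF^\times$ of constant valuation $\gamma\notin\Z$, then $\Se(A)=0$.
\end{lem}
\begin{proof}
By Lemma~\ref{contract}, $A\cong\LL U$, where $U$ has a definable map to $\gamma^\sharp$. No nonempty cell in the graph of this map is integral. Now apply Lemma~\ref{inv}.
\end{proof}

\begin{lem}\label{residual}
Let $Z$ be an affine complex variety and $z:Z\to\A^r$ a quasi-finite morphism. Then the set $Z_z=\{(p,x)\in Z(\C)\times\OO^r:\res x=z(p)\}$ satisfies $\Se(Z_z)=[Z]\otimes1$.
\end{lem}
\begin{proof}
After partitioning $Z$, each $z_i$ vanishes identically or nowhere. In the former case, translate the coordinate $x_i$ by $1$. Then $Z_z$ becomes the lift of $Z$, viewed as an object of $\RES[r]$.
\end{proof}

\section{Motivic Milnor fiber}\label{sec:milnor}

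\subsection{Computing on a resolution}

\begin{nota}
Let $N=(N_0,\ldots,N_n)$ be positive integers with $\gcd N=1$. Let
\[
\Delta_N=\Bigl\{\gamma\in\Q_{>0}^{n+1}:\sum_iN_i\gamma_i=1\Bigr\}.
\]
Identify the affine hull of $\Delta_N$ with $\Q^n$ so that its integral points correspond to $\Z^n$. Put $\langle N\rangle=\beta(\Delta_N)\in\Sy_n$.
\end{nota}

Let $\mathcal X$ be a regular, flat, separated scheme of finite type over $\C[[t]]$ whose special fiber $\sum_iN_iE_i$ has strict normal crossings. For a subvariety $Z$ of the special fiber, let $\tube Z$ be the definable set of points of $\mathcal X(\OO)$ that specialize into $Z$.

\begin{prop}\label{snc}
We have
\[
\Se(\tube Z)=\sum_{\gcd N_I=1}[E_I^\circ\cap Z]\otimes\langle N_I\rangle .
\]
\end{prop}
\begin{proof}
By additivity and noetherian induction, we may assume that $Z\subseteq E_I^\circ$ is affine, and we may shrink $\mathcal X$ around a closed point $p$ of $Z$. So let $\mathcal X$ be affine, with $t=u\prod_{i\in I}y_i^{N_i}$ for a unit $u$. If $m=\gcd N_I>1$, the function $\prod_iy_i^{N_i/m}$ has constant valuation $1/m$ on $\tube Z$, and Lemma~\ref{vanish} applies.

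If $m=1$, multiply the $y_i$ by powers of $u$ to arrange $u=1$. Complete $y$ to a regular system of parameters $(y,z)$ at $p$. The resulting morphism to $\operatorname{Spec}\C[[t]][y,z]/(\prod_iy_i^{N_i}-t)$ is \'etale at $p$, hence everywhere after shrinking. By Hensel's lemma it induces a definable bijection
\[
\tube Z\longrightarrow Z_z\times\Bigl\{y\in\MM^I:\prod_iy_i^{N_i}=t\Bigr\}.
\]
A monomial change of coordinates identifies the second factor with the lift of $\Delta_{N_I}^\sharp$, where $\Delta_{N_I}$ is viewed in $\Q^{|I|-1}$. We conclude by Lemma~\ref{residual}.
\end{proof}

If $\mathcal X$ is proper with generic fiber $X$, we get $\Se_0(X)=\sum_{N_i=1}[E_i^\circ]$, which is the motivic Serre invariant of $X$.

Now let $f$ and $h$ be as in the introduction. Our resolutions are isomorphisms over $\{f\neq0\}$. Base change along $\operatorname{Spec}\C[[t]]\to\A^1$ gives a scheme $\mathcal X$ as above, and the tube of $h^{-1}(0)$ is the nonarchimedean Milnor fiber $F_f=\{x\in\MM^d:f(x)=t\}$. Therefore
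\begin{equation}\label{milnor}
\Se(F_f)=\sum_{\gcd N_I=1}[E_I^\circ\cap h^{-1}(0)]\otimes\langle N_I\rangle ,
\end{equation}
and the right side does not depend on $h$.

\begin{exam}\label{mono}
If $pq'-qp'=1$, then $\Delta_{(p,q)}$ is the interval $(p'/p,\,q'/q)$. So
\[
\Se(F_{x^py^q})=\langle p,q\rangle=\e_{p'/p}-\e_{q'/q}.
\]
This is $0$ for $xy$, and it is the element $-\e_{1/3}$ of infinite order for $xy^3$. Both germs have the motivic Milnor fiber $1-[\A]$.
\end{exam}

\subsection{All the A'Campo formulas}

\begin{thm}\label{class}
A function $c$ with values in $G$ is an A'Campo formula if and only if there are homomorphisms $\varphi_m:\Sy\to G$, for $m\geq1$, such that $c(mN)=\varphi_m(\langle N\rangle)$ whenever $\gcd N=1$. The $\varphi_m$ are unique.
\end{thm}
\begin{proof}
For a nonzero tuple $N$ of nonnegative integers, let $\tilde c(N)$ be the value of $c$ on its nonzero entries. For a set $J$ of indices and $j\in J$, let $N^{J,j}$ be obtained from $N$ by replacing $N_j$ with $\sum_{i\in J}N_i$.

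Consider the monomial $f=\prod_iy_i^{N_i}$. It is resolved by the identity map. If $\sum_{i\in J}N_i>0$, it is also resolved by the blowup of $\{y_i=0,\ i\in J\}$. The fiber of this blowup over $0$ is a projective space whose strata are torus invariant, so only the fixed points of the torus contribute to \eqref{acampo}. Thus the two resolutions give the same sum if and only if
\begin{equation}\label{local}
\tilde c(N)=\sum_{j\in J}\tilde c(N^{J,j}).
\end{equation}

Suppose that $c$ comes from homomorphisms $\varphi_m$. All the tuples in \eqref{local} have the same gcd, say $m$. So \eqref{local} follows from \eqref{milnor} for the monomial with exponents $N/m$, by applying $\chi\otimes\varphi_m$. Now take any $f$, any resolution, and a blowup whose center lies in the divisor $\sum_i E_i$ and has normal crossings with it. Near each point of the center, this is the monomial situation above. By \eqref{local}, integration against the Euler characteristic along the blowup carries the constructible function $c(N_I)$ upstairs to the one downstairs. So \eqref{acampo} does not change. By weak factorization \cite{AKMW}, $c$ is an A'Campo formula.

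Conversely, let $c$ be an A'Campo formula, so that \eqref{local} holds. Let $N'$ have positive entries and let $J'$ be a nonempty set of its indices. Apply \eqref{local} to $(0,N')$, with $J$ consisting of $J'$ and the new index, and subtract \eqref{local} for $N'$ and $J'$. We get
\begin{equation}\label{collapse}
c\Bigl(\sum_{i\in J'}N'_i,\ N'\Bigr)=0.
\end{equation}
Put $c_0(N)=c(N)$ if all entries of $N$ are positive, and $c_0(N)=0$ otherwise. We claim that $c_0(N)=\sum_{j\in J}c_0(N^{J,j})$ for every $J$ with at least two elements. If $N$ has no zero entry, this is \eqref{local}. If $N$ has exactly one zero entry and its index is in $J$, this is \eqref{collapse}. In all other cases every tuple involved has a zero entry.

Fix $m$ and $n$. For an $(n+1)$-dimensional unimodular cone $\sigma\subseteq\Q^n\times\Q_{\geq0}$, let $N(\sigma)$ be the tuple of the last coordinates of its generators. Its gcd is $1$, and every tuple of nonnegative integers with gcd $1$ occurs. By the claim, $\sigma\mapsto c_0(mN(\sigma))$ is additive under star subdivisions. Apply Lemma~\ref{extend} and slice the cones by $\Q^n\times\{1\}$. Since $N(\sigma)$ is invariant under $\GL_n(\Z)\ltimes\Z^n$, we obtain a homomorphism $\Po_n\to G$.

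This homomorphism kills $\rho\,\Po_{n-1}$. Indeed, the cone over $(0,\infty)\times I$ can be cut into unimodular cones that all have $(1,0,\ldots,0)$ as a generator. By Proposition~\ref{poly}, it therefore factors through a homomorphism $\varphi_m:\Sy_n\to G$. If $N(\sigma)=N$ has positive entries, the slice of $\sigma$ is equivalent to $\Delta_N$ up to its boundary. Hence $c(mN)=\varphi_m(\langle N\rangle)$.

Finally, $\Po_n$ is generated by the slices of unimodular cones, and the slice of a cone $\sigma$ with a zero entry in $N(\sigma)$ is a multiple of $\rho$. So the symbols $\langle N\rangle$ generate the group $\Sy$, which gives uniqueness.
\end{proof}

\section{The Dehn invariant of a variety}\label{sec:bir}

Taking $\tilde\C$-points gives a ring homomorphism $\K\Var_K\to\K\VF_*$. We have $\Se(\A^1_K)=1+\beta(\Q)=1$.

\begin{defn}
Let $A\in\VF[n]$. Its \emph{Dehn invariant} is the class $D_n(A)$ of $\Se(A)$ in $\mathcal F_n/\mathcal F_{n-1}$. Its \emph{numerical Dehn invariant} is $\delta_n(A)=(\chi\otimes\mathrm{id})(\Se_n(A))\in\Sy_n$.
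\end{defn}

Both are additive and vanish on $\VF[n-1]$, by Theorem~\ref{main}. For a smooth proper variety of dimension $n$ with a strict normal crossing model, Proposition~\ref{snc} shows that $\delta_n$ is the class in $\Po/(\rho)$ of the union of those $n$-simplices of the skeleton whose multiplicities have gcd $1$.

\begin{thm}\label{bir}
For $K$-varieties $X$ of dimension $n$, the elements $D_n(X)$ and $\delta_n(X)$ are birational invariants, and they vanish if $X$ is ruled over $K$. The values of $\delta_n$ on smooth projective varieties span $\Sy_n\otimes\Q$.
\end{thm}

For the last claim we need to compute with twisted forms. Let $\mu_N$ act on a quasi-projective complex variety $Y$, and put
\[
Y^{\mathrm{tw}}=\bigl(Y\times\operatorname{Spec}\C((t^{1/N}))\bigr)/\mu_N .
\]
An eigenfunction $y$ on $Y$ has \emph{weight} $a\in\Q/\Z$ if $t^ay$ descends to $Y^{\mathrm{tw}}$.

\begin{prop}\label{fix}
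The assignment $Y\mapsto\Se(Y^{\mathrm{tw}})$ defines a ring homomorphism on $\K^{\hat\mu}\Var_\C[[\A]^{-1}]$. If $Y$ is smooth and projective, then
\[
\Se(Y^{\mathrm{tw}})=\sum_F[F]\otimes\prod_i(1+\e_{a_i(F)}),
\]
where $F$ runs over the components of the fixed locus and the $a_i(F)$ are the weights on the conormal bundle of $F$.
\end{prop}
\begin{proof}
Twisting is additive and multiplicative, and it turns a linear action into an affine space. This gives the first claim.

For the formula, use the reduction map $Y^{\mathrm{tw}}(\tilde\C)=Y(\OO)\to Y(\C)$. The preimage of an invariant locally closed subset is definable, since it is locally given by conditions on the valuations of eigenfunctions. So we may compute piece by piece.

If $p$ is not a fixed point, then on an invariant affine neighborhood of $p$ there is an eigenfunction $y$ of weight $a\neq0$ with $y(p)\neq0$. Over any invariant piece on which $y$ does not vanish, $t^ay$ has constant valuation $a\notin\Z$. By Lemma~\ref{vanish}, the complement of the fixed locus contributes $0$.

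Near a point of $F$, choose \'etale coordinates $(z,y)$ with $z$ invariant, $y_i$ of weight $a_i=a_i(F)$, and $F=\{y=0\}$. Let $Z$ be an affine piece of $F$ in this chart. By Hensel's lemma, the reduction map and the functions $z$ and $t^{a_i}y_i$ identify the preimage of $Z$ with $Z_z\times\prod_i\{\val x>a_i\}$. We conclude by Lemma~\ref{residual}.
\end{proof}

In particular, for $\dim Y=n$, the element $\delta_n(Y^{\mathrm{tw}})$ is the sum of the products $\e_{a_1}\cdots\e_{a_n}$ over the isolated fixed points. This is the antisymmetric form of the invariant of \cite{KPT}.

\begin{proof}[Proof of Theorem~\ref{bir}]
Birational varieties differ by sets of smaller dimension, which gives the first claim. A ruled variety is birational to some $Z\times\A^1$, and $\Se(Z\times\A^1)=\Se(Z)\in\mathcal F_{n-1}$.

Let $a\in\Q/\Z$ have order $N>1$. Let $\mu_N$ act on the projective Fermat curve $y^N=z^N-1$ so that $y$ has weight $a$ and $z$ is invariant. There are $N$ fixed points, all with conormal weight $a$. So the twisted curve has $\delta_1=N\e_a$. Products of $n$ such curves realize a nonzero integer multiple of every monomial of $\Sy_n$.
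\end{proof}

The next example illustrates that the torsion of $\Sy$ and the coefficients in $\Kb$ also carry information.

\begin{exam}
Let $k\geq1$ and $n=k+1$. Let $X$ be the cubic $n$-fold over $K$ given by
\[
x_0^3+x_1^3+x_2^3+t\,x_0y_1^2+y_1y_2^2+\cdots+y_{k-1}y_k^2=0 .
\]
It is the twist of the cubic $Y$ with $t=1$, where $y_j$ has weight $a_j=(-2)^{-j}$. The cubic $Y$ is smooth. Indeed, at a singular point we have $x_1=x_2=0$. Put $y_0=x_0$ and let $y_j$ be the last nonzero coordinate. The derivative in $y_j$ forces $j>0$ and $y_{j-1}=0$, and then the derivative in $y_{j-1}$ forces $y_j=0$.

The fixed locus of $Y$ consists of points and of a plane cubic $F$ with conormal weights $a_1,\ldots,a_k$. Let $g:\Kb\to\Z$ take the coefficient of $u$ in the Hodge-Deligne polynomial evaluated at $(u,u^{-1})$. Then $g(F)=-1$, and $g$ vanishes on points. Consider the coefficient of $e_1\cdots e_k$ in $g\otimes\theta$, with $\theta$ as in Example~\ref{two}. It vanishes on $\mathcal F_{n-1}$ and equals $1$ on $\Se(X)$. So $D_n(X)\neq0$. Thus, even modulo $[\A]-1$, the class of $X$ in $\K\Var_K$ is not a combination of classes of varieties of smaller dimension. In particular, $X$ is not ruled over $K$.
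\end{exam}

\section{The bounded integral and Hilbert's third problem}\label{sec:bounded}

For a bounded definable $I\subseteq\Q^2$, let $A_I=\val^{-1}(I)\subseteq(\VF^\times)^2$. Equip it with the volume form $(x,y)\mapsto-\val x-\val y$, which is the valuation of $dx\,dy/xy$. This is a proper invariant object in the sense of \cite{FY}, and its bounded integral is represented by $I^\sharp$. By the definition in \cite[\S~8]{FY}, its motivic zeta function is
\[
Z(A_I)(T)=[\Gm]^2\sum_{m\geq1}\lambda_m(I)\,T^m,
\]
where $\lambda_m(I)$ is the number of points of $I$ with coordinates in $m^{-1}\Z$.

\begin{thm}\label{hilbert}
There are bounded definable sets $I,J\subseteq\Q^2$ such that $Z(A_I)=Z(A_J)$, but $\delta_2(A_I)-\delta_2(A_J)$ has infinite order.

Consequently, for no definable set $B$ of dimension at most two is there a definable bijection between $A_I\sqcup B$ and $A_J\sqcup B$, even after removing sets of dimension at most one. The bounded integrals of $A_I$ and $A_J$ differ by an element of infinite order.
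\end{thm}
\begin{proof}
The maps $\lambda_m$ and $\beta$ are additive, multiplicative, and invariant under integral translations. We extend them linearly to formal combinations of sets. For $1\leq a\leq10$, put
\[
u_a=11\Bigl[\Bigl(0,\frac{11-a}{11}\Bigr]\Bigr]-11\Bigl[\Bigl(0,\frac a{11}\Bigr]\Bigr]+(2a-11)\bigl[(0,1]\bigr],
\]
and read the index modulo $11$. Let $b:\Z/11\to\Z$ be given by $b(0)=0$ and $b(x)=2x-11$ for $1\leq x\leq10$. Since $\lambda_m((0,\gamma])=\lfloor m\gamma\rfloor$ and $\beta((0,\gamma])=-\e_\gamma$, we find
\[
\lambda_m(u_a)=b(ma),\qquad \beta(u_a)=22\,\e_{a/11}.
\]
Consider the formal combination of rectangles
\[
w=\sum_{a=1}^{10}\bigl(u_a\times u_a-5\,u_a\times u_{3a}\bigr).
\]
If $11$ divides $m$, then $\lambda_m(w)=0$. Otherwise multiplication by $m$ permutes the nonzero residues, and
\[
\lambda_m(w)=\sum_ab(a)^2-5\sum_ab(a)b(3a)=330-5\cdot66=0 .
\]
On the other hand, the homomorphism $\varphi$ of Example~\ref{eleven} gives
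\[
\varphi(\beta(w))=22^2\cdot10\cdot\bigl(\eta(1)-5\eta(3)\bigr)\neq0 .
\]

Translate the rectangles in $w$, counted with multiplicity, by integral vectors so that they become disjoint. Let $I$ be the union of those with a positive sign and $J$ the union of the others. Then $Z(A_I)=Z(A_J)$, and $\delta_2(A_I)-\delta_2(A_J)=\beta(w)$ has infinite order.

The statement about $B$ follows because $\delta_2$ is additive, invariant under definable bijections, and zero in dimension at most one. For the last statement, recall that the bounded integral is an isomorphism on the Grothendieck ring of proper invariant objects \cite[\S~7]{FY}, and that the morphisms between such objects are definable bijections.
\end{proof}

\end{document}
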